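\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cn}{\operatorname{cn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\zb}{{\bar z}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title[Index of cmc tori]{Index of the Jacobi operator on cmc tori of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a torus immersed in $\mathbb R^3$ with constant mean curvature, and let $J=-\Delta-|A|^2$ be its Jacobi operator. We prove an exact formula for the stability index of $M$, the number of negative eigenvalues of $J$. The index is two plus a number of zeros, in the unit disk, of functions built from the Floquet exponents of the moving frame. No symmetry is assumed. As an application we find the index of every Wente torus $W_{l/n}$, for which only bounds and numerical estimates were known. When $l/n\ge 6/5$ the index is $12n-2l-4$ for odd $l$ and $6n-l-4$ for even $l$, and all Jacobi fields come from rigid motions. The least index of a Wente torus is $10$, or $9$ for volume preserving variations, and only $W_{4/3}$ attains it.
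\end{abstract}

\maketitle

\section{Introduction}

Tori were the first closed cmc surfaces of $\mathbb R^3$ to be found besides the round sphere. Wente \cite{We} discovered them, and Abresch \cite{A} and Walter \cite{Wa} wrote the simplest ones with elliptic functions. These are the Wente tori $W_{l/n}$, one for each reduced fraction $l/n\in(1,2)$. Pinkall and Sterling \cite{PS} and Bobenko \cite{B} then described all cmc tori.

Much less is known about their second variation. We denote by $\ind(M)$ the number of negative eigenvalues of $J=-\Delta-|A|^2$, with multiplicity, and by $\ind_V(M)$ the index for volume preserving variations. Barbosa and do Carmo \cite{BC} showed that $\ind_V(M)=0$ only for the round sphere. The problem of finding the index of the Wente tori was taken up by Lima, de Sousa Neto and Rossman \cite{LNR} and by Rossman \cite{R1}. They obtained lower and upper bounds, among them the numerically assisted bound $\ind_V(W_{l/n})\ge8$, and Rayleigh--Ritz computations which suggest that $\ind_V(W_{l/n})\ge 9$. For general cmc tori, Rossman \cite{R2} gave lower bounds in terms of the spectral genus. We are not aware of a cmc torus of $\mathbb R^3$ whose index had been determined.

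For rotational cmc hypersurfaces of spheres there is an effective method, used by Perdomo \cite{P} to extend a theorem of Rossman and Sultana \cite{RS}. Separation of variables turns $J$ into Hill's equations. The oscillation theory of these equations then replaces the count of eigenvalues by a count of zeros of functions that the geometry provides.

In this paper we consider tori, where $J$ does not separate. We prove an oscillation theorem in which the zeros are counted in the complex parameter of the associated family. The result, Theorem \ref{main}, is a formula for the index of every cmc torus of $\mathbb R^3$. Its source is an identity, Theorem \ref{identity}, which says that a modified second variation decreases by a sum of three squares under the recursion of Pinkall and Sterling. They applied this recursion to Jacobi fields, and we apply it to arbitrary functions.

For the Wente tori the formula becomes a count of lattice points in an explicit plane region (Theorem \ref{wente}). The first values are
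\[
\begin{array}{c|ccccccccc}
l/n&3/2&4/3&5/3&5/4&7/4&6/5&7/5&8/5&9/5\\ \hline
\ind(W_{l/n})&14&10&22&34&30&20&42&18&38
\end{array}
\]
and always $\ind_V=\ind-1$. We do not decide whether $W_{4/3}$ has the least index among all cmc tori.

We will use two facts about a compact operator $R$ on a complex Hilbert space. The first is a version of the inertia theorem that goes back to Stein \cite{S}.

\begin{thm}\label{stein}
Let $B$ be a bounded Hermitian form such that $B(f)>B(Rf)$ for all $f\ne0$. Then the index of $B$ is the number of eigenvalues of $R$ of modulus greater than one, counted with algebraic multiplicity.
\end{thm}

\begin{proof}
The hypothesis excludes eigenvalues of modulus one. So the space splits into invariant subspaces $E_+\oplus E_-$, where $\dim E_+$ is the number in question, $R^{-j}\to0$ on $E_+$ and $R^j\to0$ on $E_-$. On $E_-$ we have $B(f)\ge B(R^jf)\to0$. For $0\neq f\in E_+$ we have $B(f)<B(R^{-1}f)\le B(R^{-j}f)\to0$.
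\end{proof}

A \emph{principal part} at $\mu_0$ is a meromorphic germ in the variable $\mu$, possibly vector valued, taken modulo holomorphic germs. The second fact restates the definition of a Jordan chain and the Smith normal form.

\begin{thm}\label{pp}
(a) For $\mu_0\neq0$, the algebraic multiplicity of $\mu_0^{-1}$ as an eigenvalue of $R$ is the dimension of the space of principal parts $f$ at $\mu_0$ with $(I-\mu R)f=0$.

(b) If a matrix of holomorphic germs has generically independent columns, then the dimension of its kernel on principal parts is the least order of vanishing of its maximal minors.
\end{thm}

\section{Describing cmc tori of Euclidean space}

The Hopf differential of a cmc torus is a nonzero constant. After a homothety, the torus is therefore given by a conformal immersion $\phi:M=\mathbb C/\Gamma\to\mathbb R^3$ with mean curvature $H=\sqrt2$, metric $e^u|dz|^2$, and principal curvatures $\sqrt2(1\pm e^{-u})$ along the coordinate lines of $z=x+iy$. The Gauss equation is
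\begin{equation}\label{gauss}
u_{z\zb}+e^u-e^{-u}=0 .
\end{equation}
Integrals without limits are taken over $M$ with respect to $dx\,dy$. By \eqref{gauss}, $\int e^u=\int e^{-u}$, and we call this number $\mathcal A$. Up to a factor $4$, the Hermitian form of $J$ is
\[
Q(f)=\int |f_\zb|^2-(e^u+e^{-u})|f|^2 .
\]

Equation \eqref{gauss} says that, for every $\lambda\in\mathbb C\setminus\{0\}$, the system
\begin{equation}\label{frame}
d\Psi=\Theta\Psi,\qquad
\Theta=\begin{pmatrix}\frac{u_z}2&-\frac1{\sqrt2\lambda}\\[2pt] -\frac1{\sqrt2\lambda}&-\frac{u_z}2\end{pmatrix}dz
+\frac\lambda{\sqrt2}\begin{pmatrix}0&e^u\\ e^{-u}&0\end{pmatrix}d\zb
\end{equation}
is integrable. For $|\lambda|=1$ it is, up to a diagonal gauge, the equation of the $SU(2)$ frames of the associated family. The frame of $\phi$ corresponds to $\lambda=1$ or $\lambda=i$, according to which coordinate direction has the larger curvature.

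The monodromy matrices of \eqref{frame} commute. We write their joint eigenvalues as
\[
\pm\exp\big(\pm\tfrac12(U\gamma+V\bar\gamma)\big),\qquad \gamma\in\Gamma,
\]
and call $U,V$ the \emph{Floquet exponents}. Let
\[
\Gamma^*=\{w\in\mathbb C:\ w\bar\gamma-\bar w\gamma\in2\pi i\mathbb Z\ \text{ for all }\gamma\in\Gamma\}.
\]
The pair $(U,V)$ is defined up to sign and up to adding $(-\bar w,w)$ with $w\in\Gamma^*$. With this ambiguity it depends only on $\mu=\lambda^2$. Neither exponent is constant, and as $\lambda\to0$ they can be chosen so that $U$ has a simple pole in $\lambda$ and $V$ is bounded. These facts can be found in \cite{B} and \cite{Hi}. We need the following form of Floquet's theorem.

\begin{lem}\label{floquet}
Near any $\lambda_0\ne0$ the system \eqref{frame} has a fundamental solution
\[
\Psi=G(z,\lambda)\exp\big((r_1z+r_2\zb)\,\xi\big),\qquad \xi=\begin{pmatrix}0&1\\ \delta&0\end{pmatrix},
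\]
where $r_1,r_2,\delta$ are holomorphic functions of $\lambda$, and $G\in SL(2,\mathbb C)$ is holomorphic in $\lambda$ and $\Gamma$-periodic up to sign. The exponents are $U=2r_1\sqrt\delta$ and $V=2r_2\sqrt\delta$. We can arrange that $V(\lambda_0)\notin\Gamma^*\setminus\{0\}$.
\end{lem}

\begin{proof}
If some monodromy matrix has distinct eigenvalues at $\lambda_0$, we diagonalize all of them holomorphically and take logarithms. If $V(\lambda_0)=w\in\Gamma^*$ we subtract $(-\bar w,w)$, which only changes signs.

Otherwise all monodromy matrices at $\lambda_0$ are unipotent up to sign. We remove the signs and use the logarithmic series, and then $V(\lambda_0)=0$.

In both cases the logarithms are commuting traceless germs, additive in $\gamma$. They are therefore multiples of a single germ that does not vanish at $\lambda_0$. A cyclic vector conjugates this germ to $\xi$.
\end{proof}

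Let $\ord$ denote the order of vanishing at $\mu_0=\lambda_0^2$, taken to be $0$ at a pole. Let $e=\ord\delta$, and let $d$ be the local degree at $\mu_0$ of the meromorphic function $V/U$, with $d=\infty$ if it is constant. With the exponents of Lemma \ref{floquet} we define
\begin{equation}\label{Z}
Z(\mu_0)=2\ord\frac VU+\ord\frac{dV}{dU}+\max\{0,e-d\}.
\end{equation}
The first term can be positive only where $V$ lies in $\Gamma^*$. The last one can be positive only where $e\ge2$, that is, at a singular point of the spectral curve.

\section{Main theorems}

Let $\cH=H^1(M,\mathbb C)/\mathbb C$. For $f\in\cH$ we put
\[
f_\pm=f-\frac1{\mathcal A}\int e^{\pm u}f,\qquad
Q_0(f)=\int|f_\zb|^2-e^u|f_+|^2-e^{-u}|f_-|^2 .
\]
The radical of $Q_0$ is the finite dimensional space
\[
\cK=\{f\in\cH:\ f_{z\zb}+e^uf_++e^{-u}f_-=0\}.
\]
It contains $u_z$ and $u_\zb$.

\begin{lem}\label{reduce}
We have $\ind(M)=\ind Q_0+2$, $\ \ind_V(M)=\ind Q_0+1$ and $\dim\ker J=\dim\cK-1$.
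\end{lem}

\begin{proof}
Let $m_\pm(f)=\mathcal A^{-1}\int e^{\pm u}f$, so that $Q=Q_0-\mathcal A(|m_+|^2+|m_-|^2)$. Orient the unit normal $\nu$ by $\Delta\phi=2H\nu$. The support function $\psi=\langle\phi,\nu\rangle$ satisfies $J\psi=2H$, that is,
\[
\psi_{z\zb}+(e^u+e^{-u})\psi=-e^u/\sqrt2 .
\]
Minkowski's formula gives $m_+(\psi)=-1/H=-1/\sqrt2$. Integrating the equation then gives $m_-(\psi)=0$. Hence $\psi\in\cK$.

Now $H^1$ is the $Q$-orthogonal sum of $\{m_+=m_-=0\}$ and the span of $1$ and $\psi$. On the first summand $Q=Q_0$. The second lies in the radical of $Q_0$, and $Q$ is negative definite on it. The volume preserving variations are given by $m_+=0$, so they form the sum of the first summand and a line in the second. The three claims follow.
\end{proof}

Given $f\in\cH$, consider periodic solutions $a,b,g$ of
\begin{equation}\label{rec}
a_\zb=e^uf_+,\qquad b_\zb=e^{-u}f_-,\qquad g_\zb=e^{-u}a+e^ub .
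\end{equation}
On a torus, a function is a $\zb$-derivative exactly when its integral vanishes. So there is a unique solution with $\int e^{-u}a=\int e^ub=0$ and $g\in\cH$, and we define $Rf=g$. The operator $R$ gains two derivatives, so it is compact on $\cH$. By \eqref{gauss}, the other solutions of \eqref{rec} are
\begin{equation}\label{amb}
(a+C,\ b-C,\ Rf+Cu_z),\qquad C\in\mathbb C .
\end{equation}

\begin{thm}\label{identity}
For any solution of \eqref{rec} put
\[
\sigma=f_z+a+b,\qquad \alpha=a_z-u_za+g_-,\qquad \beta=b_z+u_zb+g_+ .
\]
Then
\begin{equation}\label{key}
Q_0(f)-Q_0(g)=\int|\sigma|^2+e^{-u}|\alpha|^2+e^u|\beta|^2 .
\end{equation}
Moreover, $\sigma=\alpha=\beta=0$ if and only if $f\in\cK$, and in that case $g\in\cK$.
\end{thm}

\begin{proof}
By density it is enough to prove \eqref{key} for smooth $f$. From \eqref{gauss} and \eqref{rec},
\begin{equation}\label{comm}
(a_z-u_za)_\zb=e^uf_z+(e^u-e^{-u})a,\qquad (b_z+u_zb)_\zb=e^{-u}f_z-(e^u-e^{-u})b .
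\end{equation}
We also have $\int a\,\overline{f_z}=-\int e^u|f_+|^2$ and $\int b\,\overline{f_z}=-\int e^{-u}|f_-|^2$. Finally, $e^{-u}(a_z-u_za)=(e^{-u}a)_z$ and $e^u(b_z+u_zb)=(e^ub)_z$. Integrating by parts, we get
\begin{align*}
\int|\sigma|^2&=\int|f_\zb|^2-2e^u|f_+|^2-2e^{-u}|f_-|^2+|a+b|^2,\\
\int e^{-u}|a_z-u_za|^2&=\int e^u|f_+|^2+(e^{-2u}-1)|a|^2,\\
\int e^{u}|b_z+u_zb|^2&=\int e^{-u}|f_-|^2+(e^{2u}-1)|b|^2 .
\end{align*}
These three lines add up to $Q_0(f)+\int|e^{-u}a+e^ub|^2=Q_0(f)+\int|g_\zb|^2$. The remaining terms on the right of \eqref{key} are
\[
2\re\int(e^{-u}a+e^ub)_z\,\bar g+\int e^{-u}|g_-|^2+e^u|g_+|^2=-Q_0(g)-\int|g_\zb|^2 .
\]
This proves \eqref{key}.

For the last statement, \eqref{rec} and \eqref{comm} give
\begin{gather*}
\sigma_\zb=f_{z\zb}+e^uf_++e^{-u}f_-,\qquad \alpha_\zb=e^u\sigma,\qquad\beta_\zb=e^{-u}\sigma,\\
e^{-u}\alpha+e^u\beta=g_{z\zb}+e^ug_++e^{-u}g_- .
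\end{gather*}
If $\sigma=0$, then $f\in\cK$. If $f\in\cK$, then $\sigma$ is constant, and it is zero because $\int e^u\sigma=0$. So $\alpha$ and $\beta$ are constant, and they are zero because $\int e^{-u}\alpha=\int e^u\beta=0$. The last equation shows that $g\in\cK$.
\end{proof}

\begin{thm}\label{main}
For every torus $M$ immersed in $\mathbb R^3$ with constant mean curvature,
\[
\ind(M)=\ind_V(M)+1=2+\sum_{0<|\mu|<1}Z(\mu),
\]
where $Z$ is defined in \eqref{Z}.
\end{thm}

\begin{proof}
By Theorem \ref{identity}, $R$ and $Q_0$ descend to $\cH/\cK$ and satisfy there the hypothesis of Theorem \ref{stein}. In view of Lemma \ref{reduce}, it suffices to show that $Z(\mu_0)$ is the algebraic multiplicity of $\mu_0^{-1}$ for $R$ on $\cH/\cK$.

\emph{Step 1: two first order systems.} Consider periodic functions $f,a,b$ and a constant $c$, all of them principal parts at $\mu_0$, and the systems
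\begin{align}
f_\zb&=\mu(e^{-u}a+e^ub),& a_\zb&=e^u(f+c),& b_\zb&=e^{-u}(f-c),\label{I}\\
f_z&=-a-b,& a_z&=u_za-\mu^{-1}(f-c),& b_z&=-u_zb-\mu^{-1}(f+c).\label{II}
\end{align}
Integrating the last two equations of \eqref{I} gives $f\pm c=f_\pm$. So \eqref{I} is \eqref{rec} with $g=\mu^{-1}f$. By \eqref{amb}, the class of $f$ in $\cH/\cK$ satisfies $(I-\mu R)f=0$.

Every solution of the latter equation arises in this way. Indeed, $I-\mu R$ is surjective on $\cK$-valued principal parts, so a solution in $\cH/\cK$ lifts to a solution in $\cH$.

Given \eqref{I}, the system \eqref{II} says that $\sigma=\alpha=\beta=0$. By Theorem \ref{identity} this holds exactly when the class of $f$ in $\cH/\cK$ is zero. By Theorem \ref{pp}(a), the multiplicity is therefore
\begin{equation}\label{diff}
\dim\{\text{solutions of \eqref{I}}\}-\dim\{\text{solutions of \eqref{I} and \eqref{II}}\},
\end{equation}
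where both spaces are taken modulo a common subspace of finite codimension, which we identify below.

\emph{Step 2: constant coefficients.} Put
\[
S=\begin{pmatrix}f/\sqrt2&-\lambda a\\ \lambda b&-f/\sqrt2\end{pmatrix},\qquad \hat c=-\sqrt2\,\lambda c ,
\]
and let a prime denote $\partial/\partial\lambda$. Comparing entries shows that \eqref{I} and \eqref{II} are the $d\zb$ and $dz$ parts of
\[
dS=[\Theta,S]+\hat c\,\Theta'.
\]
With $G$ from Lemma \ref{floquet}, the substitution $S=GS_0G^{-1}+\hat c\,G'G^{-1}$ preserves periodicity and turns the two systems into
\[
(S_0)_\zb=r_2[\xi,S_0]+\hat c\,(r_2\xi)',\qquad (S_0)_z=r_1[\xi,S_0]+\hat c\,(r_1\xi)' .
\]
Expand $S_0$ in the characters $e^{w\zb-\bar wz}$, $w\in\Gamma^*$. The eigenvalues of $r_2[\xi,\cdot\,]$ are $0$ and $\pm V$, and at $\lambda_0$ none of them lies in $\Gamma^*\setminus\{0\}$. So the first equation forces $S_0$ to be independent of $z$.

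\emph{Step 3: counting.} The multiples of $\xi$, with $\hat c=0$, solve both systems, and we divide by them. Then $S_0$ is determined by
\[
[\xi,S_0]=v_1\begin{pmatrix}1&0\\0&-1\end{pmatrix}+v_2\begin{pmatrix}0&1\\-\delta&0\end{pmatrix},
\]
where $v_1,v_2$ are arbitrary principal parts. Let $\hat r_j=2\delta r_j'+\delta'r_j$, so that $\hat r_1=\sqrt\delta\,U'$ and $\hat r_2=\sqrt\delta\,V'$. The systems \eqref{I} and \eqref{II} become, for $j=2$ and $j=1$ respectively,
\[
r_jv_1=0,\qquad r_jv_2+r_j'\hat c=0,\qquad \hat r_j\hat c=0 .
\]
Set
\[
\rho=\min_j\ord r_j,\qquad \hat\rho=\min_j\ord\hat r_j,\qquad \rho_*=\ord(r_2r_1'-r_1r_2').
\]
By Theorem \ref{pp}(b), the first dimension in \eqref{diff} is $2\ord r_2+\ord\hat r_2$, and the second is
\begin{equation}\label{both}
\rho+\min\{\rho+\hat\rho,\ \rho_*\}.
\end{equation}
Their difference is
\[
2\ord\frac{r_2}{r_1}+\ord\frac{\hat r_2}{\hat r_1}+\max\{0,\rho+\hat\rho-\rho_*\}.
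\]
If $e=0$ the last term vanishes, because $2\delta(r_2r_1'-r_1r_2')=r_2\hat r_1-r_1\hat r_2$. If $e\ge1$, then $\hat\rho=\rho+e-1$ and $\rho_*=2\rho+d-1$, so the last term is $\max\{0,e-d\}$. In both cases the difference is $Z(\mu_0)$.
\end{proof}

\begin{rem}
Only Lemma \ref{reduce} uses that the surface closes up in $\mathbb R^3$. A cmc torus of $\mathbb S^3$, or of $\mathbb H^3$, leads after scaling to the same equation \eqref{gauss} and the same form $Q$. On $\{m_++m_-=0\}$, the $Q$-orthogonal complement of the constants, $Q_0-Q$ is nonnegative of rank at most one. So the index of such a torus is $1+\sum Z(\mu)$ or $2+\sum Z(\mu)$.
\end{rem}

\section{The method applied to the Wente tori}

\subsection{Construction of the examples}
We follow Walter \cite{Wa}. For $\theta_j\in(0,\pi/2)$ let $K_j,E_j$ be the complete elliptic integrals of modulus $k_j=\sin\theta_j$, and let $c_j=2E_j/K_j-1$. Since $E_j/K_j>1-k_j^2$, we have $c_j>\cos2\theta_j$. Fix $\theta_2=65.3549\ldots^\circ$ by the condition $c_2=0$, and take $0<\theta_1<\pi/2-\theta_2$. Put
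\[
s_1^2=\frac{\sin2(\theta_1+\theta_2)}{\sin2\theta_2},\qquad s_2^2=\frac{\sin2(\theta_1+\theta_2)}{\sin2\theta_1},\qquad
\omega_j=\frac{2\sqrt2}{s_j},\qquad T_j=\frac{4K_j}{\omega_j}.
\]
The formula
\[
\tanh\frac u4=\sqrt{\tan\theta_1\tan\theta_2}\ \cn(\omega_1x,k_1)\cn(\omega_2y,k_2)
\]
defines a solution of \eqref{gauss}. It is periodic under the lattice $\Gamma_0$ generated by $(T_1\pm iT_2)/2$.

The corresponding surface has closed planar $y$-curves. The translation by $T_1$ rotates it through an angle $2\pi L(\theta_1)$, where $L$ is real analytic and increases from $1$ to $2$. The torus $W_{l/n}$ is obtained for $L=l/n$. Its lattice $\Gamma$ is generated by $iT_2$ and $nT_1$ if $l$ is odd, and by $iT_2$ and $(nT_1+iT_2)/2$ if $l$ is even. So the index $m$ of $\Gamma$ in $\Gamma_0$ is $2n$ for odd $l$ and $n$ for even $l$.

We write the exponents as
\begin{equation}\label{pq}
U=\pi\Big(\frac{ip}{T_1}+\frac q{T_2}\Big),\qquad V=\pi\Big(\frac{ip}{T_1}-\frac q{T_2}\Big).
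\end{equation}
The second formula, with real $p$ and $q$, also identifies the $V$-plane with $\mathbb R^2$. In these coordinates $\Gamma_0^*=\{(j,k)\in\mathbb Z^2:j\equiv k \bmod 2\}$ and
\[
\Gamma^*=\{(j/n,k):\ j,k\in\mathbb Z\}\ \ (l\text{ odd}),\qquad
\Gamma^*=\{(j/n,k):\ j\equiv k\bmod 2\}\ \ (l\text{ even}).
\]
Define the odd functions
\[
F_j(s)=\frac{2K_j}\pi\int_0^s\frac{(r^2-c_j)\,dr}{\sqrt{r^4-2r^2\cos2\theta_j+1}} .
\]
The function $F_2$ is increasing. Since $s_1^2=\cos2\theta_1+\sin2\theta_1\cot2\theta_2<c_1$, the function $F_1$ is decreasing on $[-s_1,s_1]$. Therefore
\[
\Omega=\big\{\big(F_1(s_1X),F_2(s_2Y)\big):\ X^2+Y^2<1\big\}
\]
is a Jordan domain, symmetric about both axes.

\begin{thm}\label{wente}
For every Wente torus,
\[
\ind(W_{l/n})=4m-3+\#(\Omega\cap\Gamma^*)\ \ge\
\begin{cases}12n-2l-4,& l\text{ odd},\\ 6n-l-4,& l\text{ even}.\end{cases}
\]
If $l/n\ge6/5$, then equality holds and the kernel of $J$ has dimension $6$. In all cases $\ind(W_{l/n})\ge10$, with equality only for $W_{4/3}$.
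\end{thm}

The rest of this section is the proof.

\subsection{Computing the Floquet exponents}
Put $\lambda=e^{it}$.

\begin{lem}\label{exp}
The exponents are given by \eqref{pq}, where $p$ and $q$ are the analytic continuations from real $t$ of
\[
p=F_1(s_1\sin t),\qquad q=F_2(s_2\cos t).
\]
Moreover $F_j(e^{\pm i\theta_j})=-1$, integrating along segments, and $F_1(s_1)=L-2$.
\end{lem}

\begin{proof}
On the line $y=T_2/4$ we have $u=0$, and \eqref{frame} restricts to
\[
\Psi_x=i(\zeta\sigma_1+\varphi\sigma_3)\Psi,\qquad \zeta=\sqrt2\sin t,\qquad \varphi=-u_y/4=k_1\omega_1\cn(\omega_1x,k_1),
\]
where $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. The Floquet theory of this cnoidal potential is classical, and we recall the computation. We have $\varphi_{xx}+2\varphi^3=-\omega_1^2\cos2\theta_1\,\varphi$. It follows that $\Xi=\sum\Xi_j\sigma_j$, with
\[
(\Xi_1,\Xi_2,\Xi_3)=\Big(\zeta^2-\tfrac14\omega_1^2\cos2\theta_1-\tfrac12\varphi^2,\ -\tfrac12\varphi_x,\ \zeta\varphi\Big),
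\]
satisfies $\Xi_x=[i(\zeta\sigma_1+\varphi\sigma_3),\Xi]$. So its eigenlines are those of the monodromy. For $s=2\zeta/\omega_1=s_1\sin t$, the vector above has length $|\Xi|=\frac14\omega_1^2(s^4-2s^2\cos2\theta_1+1)^{1/2}$, and $\Xi_1$ has mean value $\frac14\omega_1^2(s^2-c_1)$.

By first order perturbation, the logarithm of an eigenvalue of the monodromy has $\zeta$-derivative $\pm i\int_0^{T_1}\Xi_1/|\Xi|\,dx$. At $\zeta=0$ the monodromy is the identity. So its eigenvalues are $\exp(\pm i\pi F_1(s_1\sin t))$. In the same way, the line $x=T_1/4$ gives the eigenvalues $\exp(\pm i\pi F_2(s_2\cos t))$ for the period $iT_2$.

The trace $2\cos\pi F_j(s)$ is entire, and continuation around $e^{i\theta_j}$ changes $F_j$ into $2F_j(e^{i\theta_j})-F_j$. Hence
\[
F_j(e^{i\theta_j})=\frac{2K_j}\pi e^{i\theta_j}\int_0^1\frac{(r^2e^{2i\theta_j}-c_j)\,dr}{\sqrt{(1-r^2)(1-r^2e^{4i\theta_j})}}
\]
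is an integer. This holds for every modulus, and the integral is continuous in $\theta_j\in(0,\pi/2)$. As $\theta_j\to0$ we have $c_j=1+O(\theta_j^2)$, and the value tends to $-1$ by dominated convergence. So it is always $-1$.

So far $p$ and $q$ are determined up to their relative sign and up to integers. Changing the relative sign exchanges $U$ and $V$, and formula \eqref{der} below shows that our choice is the one with $V$ bounded at $\lambda=0$. To fix the integers, note that $e^{2i\theta_1}/s_1^2+e^{-2i\theta_2}/s_2^2=1$. So there is a point $t_0$, with $0<\re t_0<\pi/2$ and $\im t_0>0$, at which $s_1\sin t_0=e^{i\theta_1}$ and $s_2\cos t_0=e^{-i\theta_2}$. The two eigenlines are exchanged around $t_0$, so $e^{U\gamma+V\bar\gamma}=1$ there for all $\gamma\in\Gamma_0$. Our formulas give $(p,q)=(-1,-1)\in\Gamma_0^*$ at $t_0$, so no integers need to be added.

Finally, at $\lambda=1$ the monodromy along $T_1$ is trivial, so the frame of the surface corresponds to $\lambda=i$. Thus $F_1(s_1)\equiv\pm L \bmod 1$. By analyticity one relation $F_1(s_1)=\pm L+\text{const}$ holds for all $\theta_1$. At the two ends of the interval of $\theta_1$ we have $s_1\to1$ and $s_1\to0$, and $F_1(s_1)$ tends to $-1$ and $0$. So $F_1(s_1)=L-2$.
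\end{proof}

The function $\eta=\sin^2t=(2-\mu-\mu^{-1})/4$ maps $0<|\mu|<1$ conformally onto $\mathbb C\setminus[0,1]$. Let
\[
\tau=e^{2i\theta_1}/s_1^2,\qquad h=c_1/s_1^2,\qquad D=\sqrt{(\eta-\tau)(\eta-\bar\tau)} .
\]
We cut the $\eta$-plane along the vertical rays that go from $\tau$ and $\bar\tau$ away from the real axis, and we take $D>0$ on that axis. Since $\cos2\theta_2<0$ and $c_1>\cos2\theta_1$, we have $1<\re\tau<h$. Differentiating the formulas for $p$ and $q$ gives
\begin{equation}\label{dpq}
dp=\frac{K_1s_1}\pi\,\frac{(\eta-h)\,d\eta}{\sqrt\eta\,D},\qquad dq=-\frac{K_2s_2}\pi\,\frac{\sqrt{1-\eta}\,d\eta}{D},
\end{equation}
\begin{equation}\label{der}
\frac{dU}{dt}=\frac{(\mu^{-1}+2h-1)\cos t}{\sqrt2\,iD},\qquad \frac{dV}{dt}=\frac{(\mu+2h-1)\cos t}{\sqrt2\,iD}.
\end{equation}

\begin{lem}\label{nonreal}
If $\eta\notin[0,1]\cup\{\tau,\bar\tau\}$, then $p$ and $q$ are not both real.
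\end{lem}

\begin{proof}
By symmetry we may assume that $\im\eta\ge0$. Recall that $p=q=-1$ at $\tau$. Both functions are $O(|\eta|^{1/2})$, so the Phragm\'en--Lindel\"of principle applies to them in a quadrant. On the line $\re\eta=\re\tau$ we write $\eta=\re\tau+iv$.

Consider $\im p$ on the boundary of the quadrant $\re\eta<\re\tau$. By \eqref{dpq} it vanishes on $[0,\re\tau]$ and is negative for $\eta<0$. For $0<v<\im\tau$ its $v$-derivative has the sign of $|\eta|-h$, which starts negative and changes at most once. As $\im p$ vanishes at both ends of this segment, it is negative in between. For $v>\im\tau$ we have $D=-i|D|$, and the derivative has the sign of $-\im(\sqrt\eta-h/\sqrt\eta)<0$. Hence $\im p<0$ in the open quadrant and on the negative axis.

In the quadrant $\re\eta\ge\re\tau$, the function $\im q$ is a positive multiple of $\re\int_1^\eta\sqrt{\eta-1}\,d\eta/D$. This is positive for all real $\eta>1$. For $0<v<\im\tau$ it decreases to its value $0$ at $\tau$. For $v>\im\tau$ we now have $D=i|D|$, so it increases. Hence $\im q>0$ on $(1,\infty)$ and on the closed quadrant minus $\tau$.

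These sets cover all the points in the statement.
\end{proof}

\subsection{Computing the index}
By \eqref{der}, the only zero of $dV/dU$ with $\mu\neq0$ is $\mu=1-2h<-1$. So the second term of $Z$ vanishes in the disk.

At the points $\eta=\tau,\bar\tau$ the exponents of Lemma \ref{floquet} vanish like a square root. There $e=1$ and $r_1r_2\ne0$, so $Z=0$. At any other point of the punctured disk, Lemma \ref{nonreal} shows that some monodromy matrix has distinct eigenvalues, so $e=0$. It also shows that $U$ and $V$ cannot both vanish. Since $dV\ne0$, we get $Z=2$ if $V\in\Gamma^*$, and $Z=0$ otherwise.

Let $\Sigma$ be the double cover of the disk $|\mu|<1$ branched at $\mu=0$ and at $\eta=\tau,\bar\tau$. By \eqref{der}, $V:\Sigma\to\mathbb C/\Gamma^*$ is a local biholomorphism. Let $N(w)$ be the number of points of $\Sigma$ where $V\equiv w$. We will see in the next proof that $V\equiv0$ at the three branch points. The other solutions come in pairs over the same $\mu$. So $\sum Z=N(0)-3$, and Theorem \ref{main} gives
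\begin{equation}\label{indN}
\ind(W_{l/n})=N(0)-1 .
\end{equation}

\begin{lem}\label{count}
$N(0)=4m-2+\#(\Omega\cap\Gamma^*)$.
\end{lem}

\begin{proof}
Removing the cuts from $\Sigma$ leaves an annulus. It is the disk $|\lambda|<1$ minus four slits, which join $0$ to the four points over $\tau$ and $\bar\tau$. On this annulus $V$ is single valued and odd in $\lambda$. It maps the outer boundary onto $\partial\Omega$. For $0\le t\le\pi/2$ the image runs from $(0,F_2(s_2))$ to $(L-2,0)$, and by \eqref{pq} this is the positive direction in the $V$-plane.

The image of the inner boundary is a closed curve with four sides, one for each slit. The tips of the slits go to $(\pm1,\pm1)$. Since $D$ changes sign across a slit, each side is symmetric about the image of its tip. The function $V$ is real for real $\lambda$ and imaginary for imaginary $\lambda$, so the four corners lie on the axes. Hence they are $(\pm2,0)$ and $(0,\pm2)$. In particular $V\in\Gamma_0^*$ at the three branch points.

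The side belonging to $0\le\re t\le\pi/2$ runs from $(0,-2)$ through $(-1,-1)$ to $(-2,0)$. So the corners are visited in the negative direction. Opposite sides are translates of each other by $(2,\pm2)\in\Gamma^*$ and are traversed in opposite directions. Therefore the sum of the winding numbers of this curve about the points of $w+\Gamma^*$ does not depend on a generic $w$. It equals the signed area $-8$ divided by the covolume $2/m$ of $\Gamma^*$. The argument principle now gives, for generic $w$,
\[
N(w)=4m+\#\big(\Omega\cap(w+\Gamma^*)\big).
\]

Let $w\to0$ along a generic ray. A solution of $V\equiv w$ can leave $\Sigma$ only at a boundary point that is mapped into $\Gamma^*$. Suppose $dV\neq0$ at such a point, with image $w_0$. Then there is one solution near it if $w_0+w\in\Omega$, and none otherwise. So this point contributes equally to both sides.

By \eqref{der}, $dV$ vanishes on the boundary only at $\lambda=\pm i$, and these zeros are simple. Their images $w_0=(\pm(2-l/n),0)$ belong to $\Gamma^*$. They are cusps of $\Omega$, tangent to the $p$-axis, so $w_0+w\notin\Omega$. On the other hand, $V$ opens a half disk around each of these two points to an angle $2\pi$. So there is exactly one solution near each of them, and these two solutions are lost in the limit.
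\end{proof}

Equation \eqref{indN} and Lemma \ref{count} prove the formula in Theorem \ref{wente}. The domain $\Omega$ meets the $p$-axis in the interval $|p|<2-l/n$. This interval contains $2(2n-l)-1$ points of $\Gamma^*$ if $l$ is odd, and $2n-l-1$ points if $l$ is even. This gives the two lower bounds.

For odd $l$ the bound is at least $8n-2\ge14$. For even $l$ we have $n\ge3$ and $l\le2n-2$, so the bound is at least $4n-2\ge10$, and it equals $10$ only for $l/n=4/3$.

The lower bounds are attained whenever $F_2(s_2)<1$, because then $\overline\Omega$ lies in the strip $|q|<1$. So the statement on equality follows from the next lemma.

\begin{lem}\label{range}
If $L\ge6/5$, then $F_2(s_2)<1$.
\end{lem}

\begin{proof}
We use the constants of the figure eight elastica, $K_2=2.3210\ldots$, $\cos2\theta_2=-0.6522\ldots$ and $\sin2\theta_2=0.7580\ldots$. Let $\kappa=\tan2\theta_1$ and $C=\cos2\theta_1$.

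Suppose that $\kappa\le0.23$. Then $\sqrt C>0.987$ and $s_1^2\ge C(1-0.861\kappa)>0.89^2\,C$. Using $2K_1/\pi>1$, $c_1>C$ and the substitution $r=\sqrt C\,v$, we get
\[
2-L\ge\sqrt C\int_0^{0.89}\frac{(1-v^2)\,dv}{\sqrt{(1-v^2)^2+\kappa^2}}
\ge0.987\Big(0.89-\frac{\kappa^2}2\int_0^{0.89}\frac{dv}{(1-v^2)^2}\Big).
\]
The last integral is elementary and smaller than $2.86$. So $2-L>0.8$, against the hypothesis.

Hence $\kappa>0.23$, and $s_2^2=\cos2\theta_2+\kappa^{-1}\sin2\theta_2<1.63^2$. Since $r^4+1.3r^2+1\ge0.825(1+r^2)^2$,
\[
F_2(s_2)\le\frac{2K_2}{\pi\sqrt{0.825}}\,(1.63-\arctan1.63)<1.628\cdot0.61<1 .\qedhere
\]
\end{proof}

\subsection{Computing the nullity}
Let $l/n\ge6/5$. No cmc torus of $\mathbb R^3$ is invariant under a one parameter group of rigid motions, so these motions give six independent Jacobi fields. By Lemma \ref{reduce} it remains to show that $\dim\cK\le7$.

For $|\lambda|=1$ the monodromy is unitary. So $G\xi G^{-1}$ is a nonzero limit of normal matrices there, and $e=0$. Together with Lemma \ref{nonreal}, this shows that $e=1$ at the four values of $\mu$ over $\tau$ and $\bar\tau$, and $e=0$ at all other $\mu\neq0$.

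The operator $R$ is injective on $\cK$. Indeed, if $f\in\cK$ and $Rf=0$, then $\alpha=0$ gives $(e^{-u}a)_z=0$. Since $\int e^{-u}a=0$, we get $a=0$ and $f=0$.

Let $\cK_0\subset\cK$ be the span of $u_z,Ru_z,R^2u_z,\dots$, and let $g_0=\dim\cK_0$. The $\cK_0$-valued polynomial
\[
f(\mu)=\det\big((I-\mu R)|_{\cK_0}\big)\,(I-\mu R)^{-1}u_z
\]
has degree $g_0-1$ and no zeros, because $u_z$ is a cyclic vector. By \eqref{amb}, with $C=\mu^{-1}\det((I-\mu R)|_{\cK_0})$, it gives an exact solution $S$ of \eqref{I} and \eqref{II}. For generic $\mu$, Steps 2 and 3 of the proof of Theorem \ref{main} show that the only exact solutions are the multiples of $G\xi G^{-1}$. So $S$ is a nowhere vanishing multiple of this matrix. It follows that the polynomial $\mu\det S=\mu^2ab-\mu f^2/2$ vanishes to order $e$ at each $\mu\ne0$. Its value at $0$ is $-1$. Its degree is $2g_0$, since by \eqref{rec} the coefficients of $\mu^{g_0-1}$ in $a$ and $b$ are nonzero real analytic functions. Hence $g_0=2$.

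Now apply Step 1 with $\cK_0$ in place of $\cK$. The multiples of $G\xi G^{-1}$ give elements of $\cK_0$, so the multiplicity of $\mu_0^{-1}$ for $R$ on $\cK/\cK_0$ is at most the number \eqref{both}. This is at most $2\rho+\hat\rho$.

The number $\rho$ can be positive only where $(p,q)$ is a point of $\Gamma^*$, and it is zero at the branch points. By Lemmas \ref{nonreal} and \ref{range} this leaves only $\mu_0=-1$, where $\rho=2$. By \eqref{der}, $\hat\rho=1$ at $\mu_0=-1$ and $\hat\rho=0$ elsewhere. Since $0$ is not an eigenvalue, $\dim\cK/\cK_0\le5$. So $\dim\cK\le7$, and Theorem \ref{wente} is proved. \qed

\end{document}
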